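\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\pO}{\partial\Omega}
\newcommand{\io}{\int_\Omega}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\ue}{u_\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Li}{L^\infty(\Omega)}
\allowdisplaybreaks

\begin{document}

\title[The log-log blow-up law]{On the log-log blow-up law in a degenerate parabolic problem and in curve shortening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We study the blow-up rate of positive solutions to
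\[
 u_t=u^2\Delta u+u^3 .
\]
In one space dimension we prove that every non-global solution of the Dirichlet problem, and every periodic solution whose blow-up is not of type I, satisfies
\[
 \|u(\cdot,t)\|_{L^\infty}=(1+o(1))\sqrt{\frac{\ln\ln\frac1{T-t}}{T-t}}\qquad\mbox{as } t\nearrow T,
\]
and we identify the blow-up profile. No symmetry or monotonicity is assumed, so the result covers all type II singularities of closed locally convex curves under curve shortening. In any dimension the same law, with an explicit constant, holds for radially nonincreasing solutions. For arbitrary solutions in bounded domains it gives a lower bound at most times, while $(T-t)^{-1/2}|\ln(T-t)|^{o(1)}$ is an upper bound.\\[5pt]
{\bf Math Subject Classification (2020):} 35B44, 35K55, 35K65, 53E10.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the speed and the shape with which positive solutions of the degenerate parabolic problem
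\begin{equation}\label{0}
 \left\{\begin{array}{ll}
 u_t=u^2(\Delta u+u),\qquad & x\in\Om,\ t>0,\\[1mm]
 u(x,t)=0, & x\in\pO,\ t>0,\\[1mm]
 u(x,0)=u_0(x), & x\in\Om,
 \end{array}\right.
\end{equation}
become unbounded. Here $\Om$ is either a bounded domain in $\R^N$ or a circle, in which case the boundary condition is void. The equation goes back to a model for the resistive diffusion of force-free magnetic fields (\cite{Low}). On a circle it governs the curvature of a locally convex curve under curve shortening, as recalled in Appendix A.

\medskip\noindent
{\bf Strongly degenerate diffusion and blow-up on large sets.}\quad
When diffusion of the form $u^p\Delta u$ with $p\ge1$ competes with a superlinear source, blow-up need not be confined to small sets. Kavallaris, Lankeit and Winkler \cite{KLW} showed this for the replicator equation $u_t=u\Delta u+u\io|\na u|^2$, whose solutions of mass larger than $1$ blow up in the whole domain (see \cite{La,LW} for unit mass). Once it is known whether and where solutions blow up, one wants to know how fast they do so. In the replicator equation the cubic source is a time-dependent multiple of $u$, which can be removed by rescaling $u$ and $t$. No such reduction is available for
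\begin{equation}\label{p}
 u_t=u^p(\Delta u+u),
\end{equation}
the classical example of regional blow-up to which \cite{KLW} refers. For $p<2$, solutions of the Dirichlet problem for \eqref{p} blow up at the rate $(T-t)^{-1/p}$ of the associated ODE (\cite{W03}); this is called type I. For $p\ge2$ that rate is exceeded (\cite{W04}), and one speaks of type II. Thus \eqref{0} is the borderline case.

The analysis of \eqref{0} began with Friedman and McLeod \cite{FM}. Since that time, formal arguments have suggested that the true rate is
\[
 \rho(t):=\sqrt{\frac{\ln\ln\frac{1}{T-t}}{T-t}}.
\]
On the circle, Angenent \cite{An} showed that type II singularities look like a cosine along a sequence of times, and for a single collapsing loop he obtained the upper bound $(T-t)^{-\frac12-\eps}$. Angenent and Vel\'azquez \cite{AV} then established the rate $\rho$ for a class of symmetric curves with one small loop, under further hypotheses on the shape of the initial curvature. Anada and Ishiwata \cite{AI} obtained a counterpart for a class of symmetric solutions of the one-dimensional Dirichlet problem. To the best of our knowledge, it has remained open whether all one-dimensional type II solutions obey this law, and the rate has not been determined for any solution of the Dirichlet problem with $N\ge2$.

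\medskip\noindent
{\bf Main results.}\quad
We shall assume throughout that
\begin{itemize}
\item[(H1)] either (D): $\Om\subset\R^N$ is a smoothly bounded domain whose principal Dirichlet eigenvalue satisfies $\lambda_1(\Om)<1$, or (P): $N=1$ and $\Om=\R/L\Z$ with some $L>0$,
\item[(H2)] $u_0\in C^0(\overline\Om)$ is positive in $\Om$ and vanishes on $\pO$.
\end{itemize}
Then \eqref{0} has a unique positive classical solution $u$, and $u$ blows up at a finite time $T$ (\cite{FM,Wie,W04}). To describe its profile, let $\ph=\ph(r)$ be the radial solution of $\Delta\ph+\ph=0$ in $\R^N$ with $\ph(0)=1$, let $R$ be its first zero, and put
\[
 \Theta(x):=\frac{\ph(|x|)}{|\ph'(R)|}\quad\mbox{if } |x|\le R,\qquad \Theta(x):=0\quad\mbox{if } |x|>R.
\]
For $N=1$ this means that $R=\frac\pi2$ and $\Theta=\cos$ on $[-\frac\pi2,\frac\pi2]$.

Our first result settles the one-dimensional problem.

\begin{thm}\label{thm:1d}
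Let $N=1$ and assume (H1) and (H2). In the case (P), suppose in addition that $\sqrt{T-t}\,\|u(\cdot,t)\|_{\Li}$ is unbounded. Then there exist $n\ge1$ and pairwise disjoint intervals $(x_j-\frac\pi2,x_j+\frac\pi2)\subset\Om$, $j=1,\dots,n$, such that
\[
 \frac{u(\cdot,t)}{\rho(t)}\to\sum_{j=1}^n\Theta(\cdot-x_j)\qquad\mbox{uniformly in $\Om$ as } t\nearrow T.
\]
In particular, $\|u(\cdot,t)\|_{\Li}/\rho(t)\to1$.
\end{thm}

Note that if several arches form, they all have asymptotically the same height. In geometric terms the theorem reads as follows.

\begin{cor}\label{cor:csf}
Let a closed immersed plane curve of positive curvature evolve by curve shortening on the maximal time interval $[0,T)$, and let $k_{\max}(t)$ be its largest curvature. Then either $\sqrt{T-t}\,k_{\max}(t)$ is bounded, or $k_{\max}(t)/\rho(t)\to1$ as $t\nearrow T$.
\end{cor}

Our method does not rely on zero-number arguments, and it also yields the exact rate in higher dimensions.

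\begin{thm}\label{thm:rad}
Let $N\ge2$ and assume (H1) and (H2), with $\Om$ a ball centered at the origin and $u_0$ radially symmetric and nonincreasing. Then $u(\cdot,t)/\rho(t)\to\Theta$ uniformly in $\Om$ as $t\nearrow T$.
\end{thm}

For instance, if $N=3$ then $\|u(\cdot,t)\|_{\Li}/\rho(t)\to\pi$. Without any assumption on the geometry, we still locate the rate up to a factor smaller than every power of $|\ln(T-t)|$.

\begin{thm}\label{thm:gen}
Let $N\ge1$ and assume (H1) and (H2).\\
(i) For every $\eps>0$,
\[
 \sqrt{T-t}\,|\ln(T-t)|^{-\eps}\,\|u(\cdot,t)\|_{\Li}\to0\qquad\mbox{as } t\nearrow T.
\]
(ii) In the case (D) there are $c>0$ and a measurable set $\mathcal N\subset(0,T)$ such that
\[
 \|u(\cdot,t)\|_{\Li}\ge c\rho(t)\qquad\mbox{for all } t\in(0,T)\setminus\mathcal N,
\]
and such that $\int_{\mathcal N\cap(0,t)}\frac{ds}{T-s}=O(|\ln(T-t)|^{2/3})$ as $t\nearrow T$.
\end{thm}

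\begin{rem}
The set $\mathcal N$ has logarithmic density zero at $T$, and by Theorems \ref{thm:1d} and \ref{thm:rad} the order of the bound in (ii) is optimal in every dimension. We do not determine the exact rate of general solutions for $N\ge2$.
\end{rem}

The proofs rest on one functional. It is obtained from the entropy $\io\ln u$ and the energy $\io(u^2-|\na u|^2)$, both familiar from \cite{GH,An}, by cutting off the entropy below a level which moves in time. This level can be placed just below $|\ln(T-t)|^{-1}$ in self-similar variables, and its logarithm is the source of the factor $\ln\ln\frac1{T-t}$.

The paper is arranged as follows. Section \ref{s2} collects basic estimates in self-similar variables. In Section \ref{s3} we introduce the truncated entropy and deduce Theorem \ref{thm:gen}, using a lemma on subsolutions which is proved in Appendix B. Section \ref{s4} describes the solution at times of small dissipation. In Section \ref{s5} we expand the entropy up to terms of order one, and find that it forces every arch to the height $\rho(t)$.

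\section{Self-similar variables: basic estimates}\label{s2}
We use the comparison principle for \eqref{0} and the following standard approximation in the case (D) (see \cite{FM,Wie,W04}). Let $\ue\ge\eps$ solve the equation in \eqref{0} with initial data $u_0+\eps$ and boundary value $\eps$. For each $T'<T$ and all small $\eps$, the function $\ue$ exists on $[0,T']$ and is smooth in $\overline\Om\times(0,T']$. As $\eps\searrow0$ it decreases to $u$, uniformly and in $C^{2,1}_{loc}(\Om\times(0,T'])$. Under the hypotheses of Theorem \ref{thm:rad}, $u(\cdot,t)$ remains radial and nonincreasing.

As in \cite{KLW}, some care is needed to exclude concentration of $\na\ue$ at the boundary.

\begin{lem}\label{lem:basic}
We have $u_t\ge-\frac{u}{2t}$ in $\Om\times(0,T)$. For each $t\in(0,T)$ the functions $|\na u|^2$ and $u\Delta u$ are integrable, with
\begin{equation}\label{ibp}
 \io\min\{u,k\}\Delta u=-\int_{\{u<k\}}|\na u|^2\qquad\mbox{for all } k\in(0,\infty].
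\end{equation}
Moreover, $\mathcal E(t):=\io(u^2-|\na u|^2)$ satisfies
\begin{equation}\label{en}
 \mathcal E(t_2)-\mathcal E(t_1)\ge2\int_{t_1}^{t_2}\io\frac{u_t^2}{u^2}\qquad\mbox{for } 0<t_1<t_2<T.
\end{equation}
\end{lem}
\begin{proof}
We first use the homogeneity argument of \cite{BC}. For $\lambda>1$ the function $\lambda u(x,\lambda^2t)$ is a solution with larger data, and hence dominates $u$. Differentiation at $\lambda=1$ gives the first claim, and the same reasoning applies to $\ue$.

In the case (P) the other claims follow by integrating by parts, so let (D) hold and fix $t$. By the first claim, $-u\Delta u\le C$ and $-\ue\Delta\ue\le C$. For $k>0$ the function $(u-k)_+$ has compact support, whence
\[
 \int_{\{u>k\}}|\na u|^2=-\io\Big(1-\frac ku\Big)_+u\Delta u\le C|\Om|.
\]
Monotone convergence as $k\searrow0$ gives the integrability and \eqref{ibp} for $k=\infty$. Finite $k$ follow by subtraction. Next,
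\[
 \int_{\{\ue-\eps<k\}}|\na\ue|^2=-\io\min\{\ue-\eps,k\}\Delta\ue\le C\io\min\Big\{1,\frac ku\Big\},
\]
and the right-hand side tends to $0$ with $k$. For small $\eps$ the sets $\{\ue-\eps\ge k\}$ lie in a fixed compact subset of $\Om$. Therefore $\io|\na\ue|^2\to\io|\na u|^2$. Since $\ue$ satisfies \eqref{en} with equality, Fatou's lemma completes the proof.
\end{proof}

From now on we write
\[
 \tau:=\ln\frac{T}{T-t},\qquad U(x,\tau):=\sqrt{T-t}\,u(x,t),\qquad h:=U(\Delta U+U),
\]
as well as $A(\tau):=\|U(\cdot,\tau)\|_{\Li}$ and $\delta_0:=e^{-\tau/2}$. We only consider large $\tau$. The letters $c$ and $C$ denote positive constants independent of $\tau$, and $\{U>\ell\}$ is the corresponding subset of $\Om$ at a fixed time. The equation and Lemma \ref{lem:basic} show that
\begin{equation}\label{h}
 (\ln U)_\tau=h-\tfrac12\qquad\mbox{and}\qquad h\ge-\delta_0^2 .
\end{equation}
In particular,
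\begin{equation}\label{slow}
 U(\cdot,\tau')\ge e^{-(\tau'-\tau)}U(\cdot,\tau)\qquad\mbox{for } \tau'\ge\tau .
\end{equation}
Comparison with the solutions of $y'=y^3$ shows that $A\ge1/\sqrt2$, so that $\Lambda:=\ln(2A)$ is positive. The rescaled energy $E:=\io(U^2-|\na U|^2)$ satisfies
\begin{equation}\label{E}
 E=\io h,\qquad E'\ge\io(2h^2-h)\qquad\mbox{and}\qquad E\le\frac{|\Om|}2 .
\end{equation}
Here and below, differential inequalities in $\tau$ are meant in integrated form between any two times. The first two relations in \eqref{E} restate \eqref{ibp} and \eqref{en}. They imply $E'\ge\frac2{|\Om|}E^2-E$, so that $E$ would become infinite at a finite $\tau$ if the third one failed.

The lower bound on $h$ makes $U$ a subsolution of a linear elliptic equation, with the following consequences.

\begin{lem}\label{lem:static}
For all $\ell\in[\delta_0,\frac14]$ we have
\begin{gather}
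 \int_{\{U\le\ell\}}|h|+\ell\int_{\{U>\ell\}}\frac{|h|}U\le C\ell A,\label{s1}\\
 \int_{\{U>\ell\}}\frac{|\na U|^2}{U}\le CA\ln\frac A\ell,\qquad
 \int_{\{U>\ell\}}\frac{|\na U|^2}{U^2}\le\frac{CA}\ell,\label{s2a}\\
 |\{U>A/2\}|\ge c.\label{s3a}
\end{gather}
Moreover, let $V:=\max\{U,\delta_0\}$ be extended to $\R^N$ by $\delta_0$ in the case (D), and periodically in the case (P). Then in the sense of distributions,
\begin{equation}\label{sub}
 \Delta V+2V\ge\one_{\{U>\delta_0\}}\frac{h_+}{U}.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{ibp}, $\io\min\{1,\frac\ell U\}h\le\ell A|\Om|$. Since $|h|\le h+2\ell^2$, this gives \eqref{s1}. On $\{U>\delta_0\}$ we have $\Delta U+2U\ge h_+/U$ by \eqref{h}. Kato's inequality then gives \eqref{sub}. Testing $-\Delta U\le2A$ by $(\ln\frac U\ell)_+$ and by $(\frac1\ell-\frac1U)_+$ gives \eqref{s2a}. Finally, $w:=(V-\frac A2)_+$ satisfies $-\Delta w\le2A\one_{\{w>0\}}$. The local maximum principle \cite[Thm.~8.17]{GT} yields $\frac A2\le CA|\{U>A/2\}|^{1/(N+1)}$.
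\end{proof}

A first, rough bound on the rate comes from testing on a subdomain, in the manner of \cite{FM,KLW}.

\begin{lem}\label{lem:rough}
We have $\int^\infty\delta_0A\,d\tau<\infty$.
\end{lem}
\begin{proof}
The claim means that $\int^T\|u(\cdot,t)\|_{\Li}dt<\infty$. In the case (D), choose a smooth domain $\Om'\subset\subset\Om$ with $\lambda:=\lambda_1(\Om')<1$ and with $|\Om\setminus\Om'|$ smaller than the constant in \eqref{s3a}. Let $\phi>0$ be its principal eigenfunction. In the case (P), let $\Om':=\Om$, $\phi:=1$ and $\lambda:=0$. Since $\partial_\nu\phi\le0$ on $\partial\Om'$, we obtain from \eqref{s3a} that for $t$ near $T$,
\[
 -\frac{d}{dt}\int_{\Om'}\frac\phi u=\int_{\Om'}\phi(\Delta u+u)\ge(1-\lambda)\int_{\Om'}\phi u\ge c\|u(\cdot,t)\|_{\Li}.
\]
Integration in time proves the lemma.
\end{proof}

\section{A truncated entropy. Proof of Theorem \ref{thm:gen}}\label{s3}

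\begin{defn}\label{def}
A locally Lipschitz function $K$, defined for large $\tau$, is called {\em admissible} if $K\to\infty$, $K\le\frac\tau2$, $0\le K'\le\frac12$ and $\int^\infty e^{-K}A\,d\tau<\infty$. Given such a $K$, we put $\delta:=e^{-K}$ and
\[
 G:=\io(\ln U+K)_+-E,\qquad D:=\int_{\{U>\delta\}}\Big(h-\frac12\Big)^2 .
\]
A sequence of times $\tau_k\to\infty$ is called {\em quiet} if $D(\tau_k)\to0$.
\end{defn}

Note that $\delta\ge\delta_0$. Also $\delta A\to0$, because $\delta A$ is integrable and, by \eqref{slow}, its logarithm decreases at a bounded rate. The following inequality is the basis of all that follows.

\begin{lem}\label{lem:mon}
If $K$ is admissible, then
\begin{equation}\label{mon}
 G'\le-2D+K'|\{U>\delta\}|+C\delta A .
\end{equation}
\end{lem}
\begin{proof}
Locally in time, $(\ln U+K)_+$ is Lipschitz and supported in a compact subset of $\Om$. Hence by \eqref{h} and \eqref{E},
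\begin{align*}
 G'&\le\int_{\{U>\delta\}}\Big(h-\frac12+K'\Big)-\io(2h^2-h)\\
 &=\int_{\{U>\delta\}}\Big(K'-2\Big(h-\frac12\Big)^2\Big)+\int_{\{U\le\delta\}}(h-2h^2).
\end{align*}
The last integral is estimated by \eqref{s1}.
\end{proof}

To extract information on $A$, we must show that large values of $\ln U$ cannot be compensated by very negative ones, unless there is dissipation.

\begin{lem}\label{lem:log}
If $K$ is admissible, then
\begin{equation}\label{log}
 c\Lambda-C-4KD\le\int_{\{U>\delta\}}\ln U\le|\Om|\Lambda .
\end{equation}
\end{lem}
\begin{proof}
The right inequality is obvious. By \eqref{s3a} there is $c_1>0$ with $\int_{\{U\ge1\}}\ln U\ge c_1\Lambda-C$. Since $1=4(h-\frac12)^2+4h(1-h)$ and $4h(1-h)\le\min\{1,4h_+\}$, we have
\[
 \int_{\{\delta<U<1\}}\ln\frac1U\le4KD+J,\qquad J:=\int_{\{\delta<U<1\}}\min\{1,4h_+\}\ln\frac1U .
\]
Let $\eta\in(0,1)$. Take $M_0$ from Lemma \ref{lem:por}, enlarged so that $M_0\ge2$ and $\eta M_0^\eta\ge1$, and put $M:=\max\{2A,M_0\}$. By \eqref{sub}, that lemma applies to $Z:=\{\delta<U<M^{-\eta},\,h>\eta\}$ and gives $|Z|\le\eta$.

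We split $J$ into three parts. The set $\{U\ge M^{-\eta}\}$ contributes at most $\eta|\Om|\ln M$. The set $\{M^{-2}\le U<M^{-\eta}\}$ contributes at most $2(|Z|+4\eta|\Om|)\ln M$. On $\{U<M^{-2}\}$ we have $U\ln\frac1U\le2M^{-2}\ln M$, so by \eqref{s1} this set contributes at most $CAM^{-2}\ln M\le C$. Altogether $J\le C\eta\ln M+C$ with $C$ independent of $\eta$. It remains to fix $\eta$ such that $C\eta\le c_1/2$.
\end{proof}

\begin{lem}\label{lem:int}
If $K$ is admissible, then $G/K$ has a finite limit as $\tau\to\infty$, and
\begin{equation}\label{int}
 \int^\infty\Big((1-2K')\frac DK+\frac{K'\Lambda}{K^2}\Big)d\tau<\infty .
\end{equation}
\end{lem}
\begin{proof}
We have
\begin{equation}\label{Gsplit}
 G=K|\{U>\delta\}|+\int_{\{U>\delta\}}\ln U-E .
\end{equation}
Thus \eqref{mon}, \eqref{log} and \eqref{E} give
\begin{align*}
 K^2\Big(\frac GK\Big)'&\le-2KD-K'\int_{\{U>\delta\}}\ln U+K'E+CK\delta A\\
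 &\le-2(1-2K')KD-cK'\Lambda+CK'+CK\delta A .
\end{align*}
Both claims follow, because $K'/K^2$ and $\delta A/K$ are integrable and $G\ge-|\Om|/2$.
\end{proof}

Next, the sets $\{U>\delta\}$ can hardly grow, and so they converge.

\begin{lem}\label{lem:chi}
If $K$ is admissible, then there is $\chi\in L^1(\Om)$ such that $\one_{\{U>\delta\}}\to\chi$ in $L^1(\Om)$ along every quiet sequence.
\end{lem}
\begin{proof}
The function $w:=(1-\frac\delta U)_+$ takes values in $[0,1]$ and satisfies
\[
 w_\tau=\one_{\{U>\delta\}}\frac\delta U\Big(h-\frac12+K'\Big)\le\one_{\{U>\delta\}}\frac{\delta|h|}U .
\]
By \eqref{s1} the right-hand side is integrable in space and time. Hence $w$ converges to some $\chi$, almost everywhere and in $L^1(\Om)$. From the elementary inequality
\begin{equation}\label{elem}
 1\le16\Big(h-\frac12\Big)^2+4|h|
\end{equation}
and \eqref{s1} we get $\|\one_{\{U>\delta\}}-w\|_{L^1(\Om)}=\int_{\{U>\delta\}}\frac\delta U\le16D+C\delta A$, which proves the claim.
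\end{proof}

Two successive choices of $K$ now give the upper bound.

\begin{lem}\label{lem:upper}
We have $\Lambda(\tau)=o(\ln\tau)$ as $\tau\to\infty$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:rough}, $K=\frac\tau2$ is admissible, so $\int^\infty\Lambda\tau^{-2}d\tau<\infty$ by \eqref{int}. According to \eqref{slow}, $\Lambda$ decreases at a rate of at most $1$. Therefore $\Lambda=o(\tau)$.

Now let $K$ be the least concave majorant of $\Lambda+2\ln\tau$ on some half-line. It is nondecreasing with $K=o(\tau)$ and $K'\to0$, and $\delta A\le\tau^{-2}$. So $K$ is admissible, and $\int^\infty D/K<\infty$ by \eqref{int}. Put $m:=\io\chi$. By \eqref{Gsplit}, \eqref{log} and Lemma \ref{lem:chi}, along every quiet sequence
\begin{equation}\label{two}
 m+c\frac\Lambda K-o(1)\le\frac GK\le m+|\Om|\frac\Lambda K+o(1).
\end{equation}
Since $\int^\infty(D+\frac\Lambda K)\frac{K'}K<\infty$ but $\int^\infty\frac{K'}K=\infty$, there is a quiet sequence along which $\Lambda/K\to0$. Hence the limit of $G/K$ is $m$. Then \eqref{two} shows that $\Lambda=o(K)$ along {\em every} quiet sequence.

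Let $\eta\in(0,1)$. On $[\tau,\tau+\eta K(\tau)]$ we have $K\le2K(\tau)$, so the infimum of $D$ over this interval is at most $\frac2\eta\int_\tau^\infty D/K=o(1)$. By the previous step and \eqref{slow}, $\Lambda(\tau)\le(\eta+o(1))K(\tau)$. Thus $\Lambda=o(K)$ as $\tau\to\infty$.

In particular, for large $C$ the concave function $\frac K2+2\ln\tau+C$ majorizes $\Lambda+2\ln\tau$, and hence also $K$. It follows that $K=O(\ln\tau)$ and $\Lambda=o(\ln\tau)$.
\end{proof}

In the opposite direction, small dissipation forces a large amplitude.

\begin{lem}\label{lem:lower}
Let (D) hold and let $K$ be admissible. If $\max\{D,\delta\}\le\ell\le\frac18$ at some large time, then $A^2\ge c\ln\frac1\ell$ at that time.
\end{lem}
\begin{proof}
Let $J:=\int_{\{U>\ell\}}\frac1U$. By \eqref{s1} and the Cauchy--Schwarz inequality,
\[
 \frac J2\le\int_{\{U>\ell\}}\frac{|h|}U+\int_{\{U>\ell\}}\frac{|h-\frac12|}U\le CA+\sqrt{\frac{DJ}\ell}\le CA+\sqrt J,
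\]
so that $J\le CA$. We apply Poincar\'e's inequality in $W_0^{1,1}(\Om)$ to $(\ln\frac U\ell)_+$. Using \eqref{s3a}, $A/\ell\ge4$ and \eqref{s2a}, we find
\[
 c\ln\frac A\ell\le\int_{\{U>\ell\}}\frac{|\na U|}U\le\Big(J\int_{\{U>\ell\}}\frac{|\na U|^2}U\Big)^{\frac12}\le CA\Big(\ln\frac A\ell\Big)^{\frac12}.
\]
Since $A\ge1/\sqrt2$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Part (i) is Lemma \ref{lem:upper}. That lemma also shows that $K=2\ln\tau$ is admissible, whence $\int^\tau D\le C\ln\tau$ by \eqref{int}. Therefore the set of large $\sigma\le\tau$ with $D(\sigma)>\sigma^{-1/2}$ has measure at most $C\tau^{1/2}\ln\tau$. At all other large times, Lemma \ref{lem:lower} with $\ell=\sigma^{-1/2}$ gives $A^2(\sigma)\ge c\ln\sigma$. As $d\tau=\frac{dt}{T-t}$, this proves (ii).
\end{proof}

\section{Almost stationary profiles}\label{s4}
In this section and the next we assume that $N=1$, or that we are in the radial setting of Theorem \ref{thm:rad}. We put $b:=|B_R|$, so that $b=\pi$ if $N=1$.

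By Lemma \ref{lem:upper}, taking a least concave majorant in the variable $\ln\tau$ provides a function $\omega$ such that for large $\tau$,
\[
 \omega\ge\sqrt{\ln\tau},\qquad A\le e^{\omega},\qquad 0\le\omega'\le\frac1\tau\qquad\mbox{and}\qquad\omega=o(\ln\tau).
\]
We fix once and for all
\[
 K:=\ln\tau+2\omega=(1+o(1))\ln\tau .
\]
Then $\frac1\tau\le K'\le\frac3\tau$ and $\delta A\le e^{-\omega}/\tau$. So $K$ is admissible, and
\begin{equation}\label{DK}
 \int^\infty\frac DK\,d\tau<\infty .
\end{equation}
In particular, quiet sequences exist. When working along such a sequence we suppress its index.

We first describe the arch around a high critical point. The important feature is the small amount by which its size exceeds $b$.

\begin{lem}\label{lem:arch}
Along a quiet sequence, let $y$ be critical points of $U$ with $\alpha:=U(y)\to\infty$, where $y=0$ in the radial setting. Let $a:=\alpha|\ph'(R)|$, and let $I$ be the component of $\{U>\alpha^{-2}\}$ containing $y$. Then $I$ eventually contains exactly one component of $\{U>1\}$, it extends to a distance $R+o(1)$ from $y$ in each direction, and
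\begin{gather}
 \sup_I\Big|\frac Ua-\Theta(\cdot-y)\Big|\to0,\qquad |\na U|=(1+o(1))a\quad\mbox{on }\partial I,\label{a1}\\
 |I|=b\Big(1+\frac{1+o(1)}{2a^2}\Big),\qquad\int_I\ln U=b\ln a+\int_{B_R}\ln\Theta+o(1).\label{a2}
\end{gather}
\end{lem}
\begin{proof}
We regard $U$ as a function of the distance $r$ from $y$. If $N=1$ we treat the two sides separately, after lifting to $\R$ in the case (P). Let $r_*\le\infty$ be the first $r$ with $U=\alpha^{-2}$. Since $\alpha^{-2}\ge e^{-2\omega}>\delta$, on bounded parts of $[0,r_*]$ we have $h/U\ge-\delta$, and $h\to\frac12$ in $L^2(r^{N-1}dr)$. The equation $U''+\frac{N-1}rU'+U=\frac hU$ gives
\begin{equation}\label{wr}
 r^{N-1}(U'\ph-U\ph')(r)=\int_0^rs^{N-1}\ph\,\frac hU\,ds .
\end{equation}

{\em Step 1: the interval $[0,\frac R2]$.} By \eqref{wr}, $(U/\ph)'\ge-C\delta$ on $[0,\min\{\frac R2,r_*\}]$. Hence $r_*>\frac R2$ and $U\ge\alpha\ph-C\delta\ge c\alpha$ on $[0,\frac R2]$. On this interval the right-hand side of \eqref{wr} is then $O(1/\alpha)$. So $(U/\ph)'=O(1/\alpha)$ on $[r_0,\frac R2]$ for each fixed $r_0>0$, and also for $r_0=0$ if $N=1$. In the radial setting we moreover know that $U\le\alpha$, whence $U/\ph\le\alpha/\ph(r_0)+o(1)$ on $[0,\frac R2]$. In both cases $U/\alpha\to\ph$ uniformly on $[0,\frac R2]$, and $U'(\frac R2)/\alpha\to\ph'(\frac R2)$.

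{\em Step 2: the interval $[\frac R2,r_*]$.} Fix $R_1>R$ and $c_0>0$ such that $\ph'\le-2c_0$ on $[\frac R2,R_1]$. Let $r_1\le\min\{r_*,R_1\}$ be maximal such that $U'\le-c_0\alpha$ on $[\frac R2,r_1]$. Then $\int_{R/2}^{r_1}U^{-2}dr\le\alpha/c_0$, and hence
\begin{equation}\label{force}
 \int_{R/2}^{r_1}\frac{|h|}U\,dr\le C\sqrt\alpha .
\end{equation}
By variation of constants, $U/\alpha-\ph\to0$ in $C^1([\frac R2,r_1])$. Thus eventually $U'(r_1)<-c_0\alpha$, and $r_1<R_1$ because $\ph(R_1)<0$. This means that $r_1=r_*$, and $r_*\to R$. We obtain \eqref{a1}, the statement on $\{U>1\}$, and the bound
\begin{equation}\label{lin}
 U(r)\ge c\alpha(r_*-r)\qquad\mbox{on }[0,r_*].
\end{equation}

{\em Step 3: the position of $r_*$.} We use \eqref{wr} at $r=r_*$ and write $\ph=(\ph-\ph(r_*))+\ph(r_*)$ in the integral. By \eqref{lin}, $\alpha(\ph-\ph(r_*))/U$ is bounded, and it tends to $1$ pointwise on $[0,R)$. With Step 1 and \eqref{force} this gives
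\[
 (1+o(1))R^{N-1}\alpha\ph'(R)\ph(r_*)+O(\alpha^{-2})=\frac1\alpha\Big(\frac{R^N}{2N}+o(1)\Big)+O(\sqrt\alpha)\ph(r_*).
\]
Since $\ph(r_*)=(1+o(1))\ph'(R)(r_*-R)$, we conclude that
\[
 r_*-R=(1+o(1))\frac{R}{2Na^2}.
\]
This is the first formula in \eqref{a2}. The second follows from it and from \eqref{a1}, because $\ln(U/a)$ is uniformly integrable on $I$ by \eqref{lin}.
\end{proof}

Unless blow-up is of type I, the solution consists of a fixed number of such arches at quiet times.

\begin{lem}\label{lem:dec}
Either (P) holds and $A$ is bounded, or there are $n\ge1$ and pairwise disjoint balls $B_R(x_j)\subset\Om$, $j=1,\dots,n$, with $nb<|\Om|$ and the following property. Along every quiet sequence, $\{U>1\}$ eventually has exactly $n$ components. Their maximum points satisfy $y_j\to x_j$ and $\alpha_j:=U(y_j)\to\infty$. The corresponding sets $I_j$ from Lemma \ref{lem:arch} are pairwise disjoint, and
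\begin{equation}\label{rest}
 \sup_{\Om\setminus\bigcup_jI_j}U\to0\quad\mbox{and}\quad|\cR|\to0,\qquad\mbox{where }\cR:=\{U>\delta\}\setminus\bigcup_jI_j .
\end{equation}
In the radial setting, $n=1$ and $x_1=0$.
\end{lem}
\begin{proof}
Consider a quiet sequence, and first let $N=1$. There are two possibilities.

(a) Along a subsequence, some critical values of $U$ converge to a number in $(0,\infty)$. Every solution of $Y''+Y=\frac1{2Y}$ with a positive initial value stays between two positive constants, since $Y'^2+Y^2-\ln Y$ is conserved. Where $U$ is bounded away from zero, it solves this equation up to an error tending to $0$ in $L^2$. By continuous dependence, $c\le U\le C$ in all of $\Om$ along the subsequence. This requires (P), and the limit in Lemma \ref{lem:chi} is then $\chi\equiv1$.

(b) The critical values accumulate only at $0$ and $\infty$. Since $A\ge1/\sqrt2$, we have $A\to\infty$, and Lemma \ref{lem:arch} applies at a maximum point of each component of $\{U>1\}$. Components of superlevel sets are nested or disjoint, and each $I_j$ contains only one component of $\{U>1\}$. So the $I_j$ are disjoint, and by \eqref{a2} their number $n$ satisfies $nb<|\Om|$. If positive, the supremum in \eqref{rest} is attained on some $\partial I_j$ or at a critical point with $U\le1$. Hence it tends to $0$.

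In the radial setting we have $A\to\infty$ by Lemma \ref{lem:lower}, and the conclusions of (b) hold with one arch by monotonicity.

In the situation (b), pass to a subsequence along which $n$ is constant and $y_j\to x_j$. Let $\zeta\ge0$ be smooth with compact support in $\Om\setminus\bigcup_j\overline{B_R(x_j)}$. Then $V\to0$ uniformly on this support, so that by \eqref{sub}, eventually
\[
 \int_{\{U>\delta\}}\zeta h_+\le\int_{\{U>\delta\}}\zeta\frac{h_+}U\le\io(\Delta\zeta+2\zeta)V\to0 .
\]
By \eqref{elem} and \eqref{h}, $\int_{\{U>\delta\}}\zeta\to0$. Thus $|\cR|\to0$, and $\chi$ is the indicator function of $\bigcup_jB_R(x_j)$. In particular $\chi\not\equiv1$.

Now $\chi$ does not depend on the sequence. If $\chi\not\equiv1$, then (a) never occurs. Moreover $\chi$ determines $n$ and the centers $x_j$, because an interval of length $k\pi$ splits into $k$ intervals of length $\pi$ in only one way. The second alternative of the lemma follows.

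If $\chi\equiv1$, then (a) holds for every quiet sequence. In particular $G-K|\Om|$ is bounded along some sequence $\tau_k\to\infty$. Since $(G-K|\Om|)'\le-2D+C\delta A$ by \eqref{mon}, we infer that $\int^\infty D<\infty$. Given any $\sigma_k\to\infty$, we can therefore find a quiet sequence with $\sigma_k'\in[\sigma_k,\sigma_k+1]$. By (a) and \eqref{slow}, $A(\sigma_k)$ has a bounded subsequence. Hence $A$ is bounded.
\end{proof}

From now on we assume the second alternative of Lemma \ref{lem:dec}. We write $a_j:=\alpha_j|\ph'(R)|$ and
\[
 z_j:=\frac{K}{a_j^2},\qquad j=1,\dots,n.
\]
Our goal is to show that $z_j\to1$. Let us call a time $\tau$ {\em good} if $D\le e^\omega/\tau$, and {\em bad} otherwise. Good times tending to infinity form a quiet sequence. Since $e^\omega\ge K$ for large $\tau$, it follows from \eqref{DK} that
\begin{equation}\label{bad}
 \int^\infty\one_{\{\tau\ \mathrm{bad}\}}\frac{d\tau}\tau\le\int^\infty De^{-\omega}d\tau<\infty .
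\end{equation}
At good times the first integral of the stationary equation gives one half of the desired conclusion.

\begin{lem}\label{lem:good}
As $\tau\to\infty$ through good times, $z_j\le1+o(1)$ for all $j$, and $|\cR|=o(1/K)$.
\end{lem}
\begin{proof}
Let $\ell:=e^{2\omega}/\tau$. Then $\ln\frac1\ell=(1-o(1))K$, and $\delta<\ell<\sqrt\delta<\alpha_j^{-2}$ for large $\tau$. With the prime denoting $\partial_x$ or $\partial_r$, the function $P:=U'^2+U^2-\ln U$ satisfies
\[
 P'=\frac{2U'}U\Big(h-\frac12\Big)-\frac{2(N-1)}rU'^2,
\]
where the last term is absent if $N=1$. By \eqref{s2a},
\[
 \int_{\{U>\ell\}}\frac{|\na U|}U\Big|h-\frac12\Big|\le C\sqrt{\frac{AD}\ell}\le C .
\]
Each component of $\{U>\ell\}$ has a boundary point, since $|\{U>\delta\}|\to nb<|\Om|$. There $P\ge\ln\frac1\ell$. We integrate $P'$ from such a point. In the radial setting we integrate inward down to $r=\frac R2$, so that the term with $N-1$ has a favorable sign. We obtain
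\[
 P\ge\ln\frac1\ell-C=(1-o(1))K\qquad\mbox{on }\{\ell<U\le1\}.
\]
On $\partial I_j$ we have $P=(1+o(1))a_j^2$ by \eqref{a1}. This proves that $z_j\le1+o(1)$.

It also follows that $U'^2\ge K/3$ on $\{\sqrt\delta<U\le1\}$. Moving uphill from a point of $\cR\cap\{U>\sqrt\delta\}$, we therefore reach some $\partial I_j$ within a distance $\alpha_j^{-2}\sqrt{3/K}=O(K^{-3/2})$. So this set has measure $O(K^{-3/2})$. Finally, by \eqref{elem} and \eqref{s1},
\[
 |\{\delta<U\le\sqrt\delta\}|\le16D+C\sqrt\delta\,A=o(1/K).\qedhere
\]
\end{proof}

\section{The exact rate. Proof of Theorems \ref{thm:1d} and \ref{thm:rad}}\label{s5}
We subtract from $G$ the value it would take if all the $z_j$ were equal to $1$, and set
\[
 F:=G-nb\Big(K+\frac12\ln K\Big)-n\int_{B_R}\ln\Theta .
\]
Along a quiet sequence, \eqref{E}, \eqref{s1} and Lemma \ref{lem:dec} give
\[
 E=\frac12|\{U>\delta\}|+o(1)=\frac{nb}2+o(1).
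\]
Together with \eqref{a2} this yields the expansion
\begin{equation}\label{exp}
 F=\frac b2\sum_{j=1}^n\Big((1+o(1))z_j-1-\ln z_j\Big)+\int_\cR(\ln U+K)+o(1),
\end{equation}
in which the integral lies between $0$ and $K|\cR|$. The function $z-1-\ln z$ is nonnegative, vanishes only at $z=1$, and tends to infinity at both ends of $(0,\infty)$. So the following lemma is what we need.

\begin{lem}\label{lem:F}
As $\tau\to\infty$, we have $F(\tau)\to0$ and $\int_\tau^{\tau+1}D\to0$.
\end{lem}
\begin{proof}
At good times, Lemma \ref{lem:good} together with \eqref{exp} and \eqref{a2} gives
\begin{equation}\label{Fgood}
 F=\frac b2\sum_j(z_j-1-\ln z_j)+o(1)
\end{equation}
and
\[
 |\{U>\delta\}|=nb+\frac{b}{2K}\Big(\sum_jz_j+o(1)\Big).
\]
We insert the latter into \eqref{mon}. At bad times we only use $K'\le3/\tau$ and \eqref{bad}. The result is
\begin{equation}\label{ode}
 F'\le-2D+\one_{\{\tau\ \mathrm{good}\}}\,\frac{bK'}{2K}\Big(\sum_j(z_j-1)+o(1)\Big)+g
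\end{equation}
with an integrable function $g\ge0$.

Let $\eta>0$. If $F>\eta$ at a large good time, then by \eqref{Fgood} one of the $z_j$ is bounded away from $1$. Since all of them are at most $1+o(1)$, there is $c_\eta>0$ such that for large $\tau$ the right-hand side of \eqref{ode} is at most
\[
 -c_\eta\one_{\{\tau\ \mathrm{good}\}}\frac{K'}K+g\qquad\mbox{whenever }F>\eta .
\]
By \eqref{bad}, the integral of $K'/K$ over the good times diverges. Hence $F\le\eta$ at arbitrarily large times. After such a time $\tau_1$, $F$ can exceed $\eta$ by no more than $\int_{\tau_1}^\infty g$. This shows that $\limsup_{\tau\to\infty}F\le0$.

On the other hand, \eqref{ode} implies $F'\le-2D+CK'/K+g$, and $\int_\tau^{2\tau}K'/K\to0$. By \eqref{bad}, for large $\tau$ there is a good time $\tau'\in[\tau,2\tau]$. Then $F(\tau)\ge F(\tau')-o(1)\ge-o(1)$ by \eqref{Fgood}. So $F\to0$, and integrating the same inequality over $(\tau,\tau+1)$ gives the second claim.
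\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:1d} and \ref{thm:rad}]
The hypotheses exclude the first alternative of Lemma \ref{lem:dec}. By Lemma \ref{lem:F} and \eqref{exp}, $z_j\to1$ for all $j$ along every quiet sequence. In view of \eqref{a1} and \eqref{rest}, this means that
\begin{equation}\label{conv}
 \frac{U}{\sqrt K}\to\sum_{j=1}^n\Theta(\cdot-x_j)\qquad\mbox{uniformly in }\Om
\end{equation}
along every quiet sequence.

Now let $\tau_k\to\infty$ be arbitrary. By the second claim of Lemma \ref{lem:F} there are quiet sequences with $\tau_k^-\le\tau_k\le\tau_k^+$ and $\tau_k^+-\tau_k^-\to0$. By \eqref{slow},
\[
 (1-o(1))U(\cdot,\tau_k^-)\le U(\cdot,\tau_k)\le(1+o(1))U(\cdot,\tau_k^+).
\]
Thus \eqref{conv} holds as $\tau\to\infty$ without restriction. Since $K=(1+o(1))\ln\ln\frac1{T-t}$, both theorems follow.
\end{proof}

\section{Appendix A: Geometric background}
Consider a closed immersed plane curve of positive curvature and rotation index $m\ge1$, and let it move with normal velocity equal to its curvature. Then the curvature stays positive, and the curve can be parametrized by its tangent angle $x\in\R/2\pi m\Z$. In this parameter the curvature solves
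\[
 k_t=k^2(k_{xx}+k),
\]
and the flow exists as long as $k$ remains bounded (\cite{GH,An}). This is \eqref{0} in the case (P) with $L=2\pi m$, so Corollary \ref{cor:csf} is a special case of Theorem \ref{thm:1d}.

Both alternatives in the corollary occur. The first one holds for circles and for the homothetically shrinking curves of Abresch and Langer \cite{AL}. The second one holds for the curves in \cite{AV}, where a small loop collapses to a cusp. The profile $\Theta=\cos$ is the curvature of the translating curve known as the grim reaper, so each arch in Theorem \ref{thm:1d} corresponds to one tip of that shape.

\section{Appendix B: A porosity estimate for subsolutions}
We finally prove the lemma used in Lemma \ref{lem:log}. The idea is that a subsolution of polynomial growth is doubling on many scales, and that on these scales the set where it is small has holes. It is borrowed from the work of Jones and Makarov \cite{JM} and of Koskela and Rohde \cite{KR}, but we need none of their results. In the case (P), functions and sets are extended periodically.

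\begin{lem}\label{lem:por}
For each $\eta\in(0,1)$ there is $M_0=M_0(\eta,\Om)$ with the following property. Let $M\ge M_0$, let $V:\R^N\to[0,M]$ be Lipschitz, and let $Z\subset\Om$ be measurable. If
\[
 \Delta V+2V\ge\one_Z\quad\mbox{in }\R^N\qquad\mbox{and}\qquad V\le M^{-\eta}\quad\mbox{on }Z,
\]
then $|Z|\le\eta$.
\end{lem}
\begin{proof}
Here $c$ and $C$ depend only on $\Om$. Put $\eps:=M^{-\eta}$. Adding $\eps$ to $V$, we may assume that $\eps\le V\le2M$, and that $V\le2\eps$ on $Z$. Let $\Om_1$ be the $1$-neighborhood of $\Om$ in the case (D), and $\Om_1:=\Om$ in the case (P). Define
\[
 S(x,r):=\sup_{B_r(x)}V\qquad\mbox{and}\qquad f_r(x):=\frac{|Z\cap B_r(x)|}{|B_r|}.
\]

{\em Step 1: choice of a scale.} Let $r_j:=4^{-j}$ for $1\le j\le J$, where $J$ is maximal with $r_J\ge\eps^{1/4}$. For large $M$ we have $J\ge c\eta\ln M$, and therefore
\[
 \sum_{j=1}^J\ln\frac{S(x,4r_j)}{S(x,r_j)}\le\ln\frac{2M}\eps\le\frac{CJ}\eta\qquad\mbox{for all }x.
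\]
Let $\lambda\in(0,1)$. The Fourier transform of $\one_{B_1}/|B_1|$ is $1+O(|\xi|)$ near $0$ and $O(1/|\xi|)$ at infinity. So Plancherel's theorem gives
\[
 \sum_{j=1}^J\|f_{4r_j}-f_{\lambda r_j}\|_{L^2(\Om_1)}^2\le C_\lambda .
\]
Hence, after enlarging $C$ and $C_\lambda$, there is one $r=r_j$ for which
\begin{equation}\label{scale}
 \int_{\Om_1}\ln\frac{S(x,4r)}{S(x,r)}\,dx\le\frac C\eta\qquad\mbox{and}\qquad\|f_{4r}-f_{\lambda r}\|_{L^1(\Om_1)}\le\frac{C_\lambda}{\sqrt J}.
\end{equation}
With $Q:=e^{2C/\eta^2}$, which does not depend on $\lambda$, we then have $S(x,4r)\le QS(x,r)$ for all $x\in\Om_1$ outside a set of measure at most $\eta/2$.

{\em Step 2: the density of $Z$ at such a point $x$.} Choose $\zeta\in C_0^\infty(B_{3r}(x))$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{2r}(x)$ and $r|\na\zeta|+r^2|\Delta\zeta|\le C$. Put $\psi:=\zeta V/S(x,4r)$, so that $0\le\psi\le1$. The local maximum principle and Caccioppoli's inequality for $-\Delta V\le2V$ give
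\[
 \int\psi\ge\frac{cr^N}Q\qquad\mbox{and}\qquad\int|\na\psi|\le Cr^{N-1}.
\]
Moreover, by the hypotheses and since $r^2\ge\sqrt\eps$,
\[
 \int_Z\psi\le\frac{2\eps}{S(x,4r)}\int_Z\zeta\le\frac{2\eps}{S(x,4r)}\int(\Delta\zeta+2\zeta)V\le C\sqrt\eps\,r^N .
\]
It follows that
\[
 \int f_{\lambda r}\psi\le\int_Z\psi+\lambda r\int|\na\psi|\le C(\sqrt\eps+\lambda)r^N .
\]
On the other hand, $f_{4r}\ge4^{-N}f_r(x)$ on $B_{3r}(x)$. Therefore
\[
 \frac cQf_r(x)\le r^{-N}\int f_{4r}\psi\le r^{-N}\int_{B_{3r}(x)}|f_{4r}-f_{\lambda r}|+C(\sqrt\eps+\lambda).
\]

{\em Step 3: conclusion.} We integrate this over $x$ and use $f_r\le1$ on the exceptional set. By \eqref{scale},
\[
 |Z|=\int_{\Om_1}f_r\le\frac\eta2+CQ\Big(\frac{C_\lambda}{\sqrt J}+\sqrt\eps+\lambda\Big).
\]
The right-hand side is at most $\eta$ if we first choose $\lambda$ small and then $M_0$ large.
\end{proof}

\end{document}
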